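# Finite-time blow-up for the Chern–Simons–Dirac and Chern–Simons–Proca–Dirac equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that global regularity fails for the Chern–Simons–Dirac system on $\mathbb R^{1+2}$. It also fails for the dynamical Chern–Simons–Proca–Dirac system and for its static reduction. For every value of the fermion mass and of the Proca constant, we construct smooth solutions with compactly supported spinor that blow up in finite time by concentrating a self-dual vortex. We determine the concentrated charge and the exact blow-up rate, including its constant. In the equivariant class the blow-up requires the adjustment of only one real parameter.

## 1. Introduction

Let $\psi:\mathbb R^{1+2}\to\mathbb C^2$ be a spinor and $A$ a real one-form with curvature $F=dA$. Let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli matrices, and put $J^0=|\psi|^2$ and $J^j=\psi^\dagger\sigma^j\psi$ for $j=1,2$. We couple the Dirac equation
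$$\partial_t\psi+\sigma^j\partial_j\psi=i(A_0+\sigma^jA_j-m\sigma^3)\psi\tag{1.1}$$
to the field equations
$$F_{12}=J^0+\mu A_0,\qquad F_{20}=J^1-\mu A_1,\qquad F_{01}=J^2-\mu A_2 .\tag{1.2}$$
For $\mu=0$ this is the Chern–Simons–Dirac system (CSD). For $\mu\ne0$ it is the Chern–Simons–Proca–Dirac system. For $\mu\neq0$ we also consider the static model of Huh and Lee [9], in which (1.2) is replaced by
$$(\mu^2-\Delta)(A_0,A_1,A_2)=(-\mu J^0+\partial_1J^2-\partial_2J^1,\ \ \mu J^1+\partial_2J^0,\ \ \mu J^2-\partial_1J^0).\tag{1.3}$$
The sign conventions of [9] are recovered by the reflection $x_2\to-x_2$, $\psi\to\sigma^1\psi$, $A_2\to-A_2$, $m\to-m$.

All three systems conserve the charge $\int|\psi|^2dx$, which is critical for the scaling of the case $m=\mu=0$. Their energy has no sign.

### Previous results

The Cauchy problem for CSD was first studied by Huh [8]. Local well-posedness in $H^s$, $s>1/4$, is due to Huh–Oh [10], Okamoto [18] and Bournaveas–Candy–Machihara [2]. Cho–Hong [5] reached a Besov endpoint.

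Global existence is known for small, regular, localized data when $m\ne0$. This was proved by Chae–Oh [4] for CSD and by Huh–Lee [9] for (1.3).

Large smooth solutions are global for several neighbouring models: CSD in one space dimension [1], and the Chern–Simons–Higgs [3] and Maxwell–Dirac [7] systems in two. For planar CSD the question has remained open; see the remarks in [4] and, recently, [14]. We know of no earlier blow-up result for any of the three systems above.

### The result

Call a spinor *$k$-equivariant* if $\psi=(u(r)e^{i(k-1)\theta},\,v(r)e^{ik\theta})$. We identify it with the pair $(u,v)$. Let
$$Q(r)=\frac{2k\,r^{k-1}}{1+r^{2k}} .$$
Then $(Q,0)$ is the self-dual vortex [6, 11, 15]. It is a static solution of massless CSD with charge $4\pi k$.

**Theorem.** *Let $k\ge3$ be an integer and $m,\mu\in\mathbb R$. Consider (1.1) coupled to (1.2), or to (1.3) if $\mu\neq0$. For every sufficiently small $b_0>0$ there is a continuous curve $\Gamma:[-1,1]\to C_c^\infty(\mathbb R^2;\mathbb C^2)$ of $k$-equivariant spinors, with $\|\Gamma(\tau)-(Q,0)\|_{H^2}\lesssim b_0$, that has the following property.*

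*Let $0<\lambda_0\le b_0^{5k+21}$. Let $\varepsilon_*$ be any smooth $k$-equivariant spinor supported in $|x|<1/\lambda_0$ with $\|\varepsilon_*\|_{H^2}\le b_0^{k+3}$. Then for some $\tau\in(-1,1)$ the smooth solution with data*
$$\psi_0(x)=\lambda_0^{-1}\big(\Gamma(\tau)+\varepsilon_*\big)(x/\lambda_0)$$
*blows up at a finite time $T$. For (1.2), the data for $A$ are given in §2. Moreover:*

1. *There is a scale $\lambda(t)$ such that $\lambda(t)|\psi(t,\lambda(t)x)|\to Q(|x|)$ uniformly as $t\to T$, and*
$$\lambda(t)=(c_k+o(1))\frac{T-t}{|\log(T-t)|^{1/(2k-2)}},\qquad c_k=2\Big(\frac{\pi}{2k^3(k-1)\sin(\pi/k)}\Big)^{1/(2k-2)} .$$
2. *The concentrated charge is quantized:*
$$\lim_{t\to T}\int_{|x|<T-t}|\psi|^2dx=\lim_{\rho\to0}\limsup_{t\to T}\int_{|x|<\rho}|\psi|^2dx=4\pi k .$$
3. *If $m=\mu=0$ and the radial components of $\varepsilon_*$ are real, one can take $\tau=0$. Thus the blow-up is stable in the class of real equivariant data.*

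Statements 1 and 2 are gauge invariant. They imply $\|\psi(t)\|_{H^s}\to\infty$ for every $s>0$, in every gauge. In particular, the smallness assumptions in [4] and [9] cannot be removed. We do not treat $k=1,2$ or non-equivariant perturbations.

### Method

We use the modulation approach developed for wave maps by Rodnianski–Sterbenz [20] and Raphaël–Rodnianski [19]. The exponent $1/(2k-2)$ also appears in [19]. The mixed energy–Morawetz functional and the shooting argument follow [12, 17]. The derivation of the rate from a flux is in the spirit of [16, 19]. Three ingredients are specific to the Dirac problem.

* Although the energy is indefinite, the linearized flow can be conjugated to a wave equation with a positive repulsive potential. This rests on the identity (3.2), the counterpart of an identity found by Kim–Kwon [12] for the Chern–Simons–Schrödinger equation; see also [13].
* There are six modulation parameters. If $\gamma$ is the phase of the vortex, their leading-order dynamics is $\partial_t^3(\lambda e^{-i\gamma/k})=0$. Collapse therefore corresponds to a simple real zero of a complex quadratic polynomial, which is one real condition.
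* The far field of the self-similar expansion is a terminating series. This gives the flux of charge through the backward light cone explicitly.

## 2. Reduction to a radial equation

**Notation.** Constants depend only on $k,m,\mu$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the real inner product of $L^2(r\,dr)$. Put
$$\dot f=rf',\qquad \Lambda f=f+\dot f,\qquad |f|_j=\sum_{i\le j}|(r\partial_r)^if| .$$
For functions of $r$, the notation $f=O(\phi)$ means that $|f|_j\lesssim_j\phi$ for every $j$. Define
$$\|f\|_{X_j}=\big\|\langle r\rangle^jr^{-2}|f|_2\big\|,\qquad X=X_0,\qquad \langle r\rangle=(1+r^2)^{1/2}.$$
Sobolev's inequality in the variable $\log r$ gives
$$|f|_1\lesssim r\langle r\rangle^{-j}\|f\|_{X_j}.\tag{2.1}$$
For equivariant spinors, $\|\psi\|_X\simeq\|\nabla^2\psi\|_{L^2(\mathbb R^2)}$. Indeed, on the angular mode $l\in\{k-1,k\}$ the relevant Mellin symbol of $r^2\Delta$ is $(1+i\varsigma)^2-l^2$. Its modulus is comparable to $1+\varsigma^2$ because $l\ge2$.

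**Local theory.** Let $\psi_0$ be smooth, equivariant and supported in the unit disc. We only consider times $t\le1$.

For (1.2) we use the Lorenz gauge, which is forced when $\mu\ne0$:
$$\partial_tA_0=\partial_1A_1+\partial_2A_2,\quad \partial_tA_1=\partial_1A_0-\mu A_2+J^2,\quad \partial_tA_2=\partial_2A_0+\mu A_1-J^1 .\tag{2.2}$$
Together with (1.1), this is a semilinear symmetric hyperbolic system with propagation speed one. Since $\partial_tJ^0+\partial_jJ^j=0$, it propagates the constraint $F_{12}=J^0+\mu A_0$.

Write $A=A_0dt+A_rdr+A_\theta d\theta$. At $t=0$ we take $A_r=0$ and determine $A_\theta$ from the constraint. We take $A_0=0$ if $\mu=0$. Otherwise we take $A_0=-\mu^{-1}\|\psi_0\|_{L^2}^2\,\varrho$, where $\varrho$ is a fixed radial bump of integral one in the unit disc. For $\mu\ne0$, the field $A$ is then supported in $|x|\le1+t$. For $\mu=0$, it is a constant multiple of $d\theta$ outside that set, and this tail is harmless by finite speed of propagation.

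Standard theory [21, Ch. 16] gives a unique smooth solution. It is equivariant, depends continuously on the data, and continues as long as $\psi$ and $A$ are bounded.

For (1.3), $A$ is obtained from $J$ by a Fourier multiplier of order $-1$. Picard iteration gives a smooth solution that continues as long as $\|\psi\|_{H^2}$ is bounded. In all cases $\psi$ is supported in $|x|\le1+t$.

**The reduced equation.** For $\psi=(u,v)$ define
$$a=\int_0^r|\psi|^2r\,dr,\qquad \Phi=-2\int_0^r\operatorname{Im}(\bar uv)\,dr,$$
$$\mathcal F(\psi)=\Big(i\Phi u-v'-\frac{k-a}{r}v,\ \ i\Phi v-u'+\frac{k-1-a}{r}u\Big).$$

**Lemma 2.1.** *There is a smooth real radial function $\vartheta$, vanishing at $t=0$, such that $e^{-i\vartheta}\psi$ solves*
$$\partial_t\psi=\mathcal F(\psi)+iW\psi\tag{2.3}$$
*with $W$ Hermitian. We call this function $\psi$ from now on. The solution continues as long as it is bounded in $H^2$.*

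*Suppose that on $[0,t_1]\subset[0,1]$ there is a function $0<\lambda(t)\le1$ with*
$$\lambda_t\le-\tfrac12\lambda^{1/4},\qquad\|\psi\|\lesssim1,\qquad\|\psi\|_X\lesssim\lambda^{-2}.$$
*Then $\lambda^3\|W\psi\|_X\lesssim\lambda^{1/4}$ on $[0,t_1]$. If $t_1=0$, the condition on $\lambda_t$ is not needed.*

*Proof.* The hypotheses give $\|\psi\|_{L^\infty}\lesssim\lambda^{-1}$, $\|J\|_{L^1}\lesssim1$, and $\|J\|_{H^j}\lesssim\lambda^{-1-j}$ for $j=0,1$. By the product estimate
$$\|\nabla^2(W\psi)\|_{L^2}\lesssim\|W\|_{L^\infty}\|\nabla^2\psi\|_{L^2}+\|\nabla^2W\|_{L^2}\|\psi\|_{L^\infty},$$
the last assertion follows from
$$\|W\|_{L^\infty}\lesssim\lambda^{-3/4},\qquad\|\nabla^2W\|_{L^2}\lesssim\lambda^{-7/4}.\tag{2.4}$$

*The system (1.2).* In polar coordinates,
$$A_\theta=a+\mu\int_0^rA_0\,r\,dr,\qquad \partial_tA_r-\partial_rA_0=2\operatorname{Im}(\bar uv)-\mu A_\theta/r .$$
The choice $\vartheta=\int_0^rA_r\,dr+\int_0^tA_0(t',0)\,dt'$ gives (2.3) with
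$$W=-m\sigma^3+\mu\int_0^rA_\theta\frac{dr}r+\mu\sigma^jC_j,\qquad C=\Big(\int_0^rA_0\,r\,dr\Big)d\theta .$$
The linear part of (2.2) is skew-adjoint, and $J$ is gauge invariant. Hence an $H^2$ bound on the new $\psi$ bounds $J$ in $H^2$ and $A$ in $L^\infty$. This proves the continuation criterion.

If $\mu=0$, (2.4) is trivial. Let $\mu\ne0$. Initially $|A_\theta|\lesssim\min(1,r^2/\lambda^2)$ and $\|\nabla A\|_{L^2}\lesssim\lambda^{-1}$. The energy estimate for (2.2) and the bound on $\lambda_t$ give
$$\|A(t)\|_{H^j}\lesssim\|A(0)\|_{H^j}+\int_0^t\lambda^{-1-j}dt'\lesssim\lambda(t)^{-j-1/4},\qquad j=0,1 .$$
The field $C$ is divergence free with curl $A_0$. Therefore $\|C\|_{L^\infty}\lesssim\|A\|_{L^2}$ and $\|\nabla^2C\|_{L^2}\lesssim\|\nabla A\|_{L^2}$. The Hessian of $\int_0^rA_\theta\,dr/r$ is bounded pointwise by a constant times $|\nabla A|$. The function itself is bounded by
$$\int_0^2|A|\,dr\lesssim\|A\|_{L^4}\lesssim\lambda^{-3/4}.$$
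This proves (2.4).

*The system (1.3).* Setting $\mu=0$ in (1.3) produces the potential $(\Phi+c(t))dt+a\,d\theta$. We remove $c(t)$ by a phase $\vartheta(t)$. Then $W+m\sigma^3$ is obtained from $J$ by Fourier multipliers bounded by $C|\xi|^{-1}\langle\xi\rangle^{-1}$. Thus $\|\nabla^2W\|_{L^2}\lesssim\|J\|_{L^2}\lesssim\lambda^{-1}$. By Hausdorff–Young, $\|W\|_{L^\infty}\lesssim1+\|J\|_{L^1}+\|J\|_{L^{4/3}}\lesssim\lambda^{-1/2}$. ∎

## 3. The approximate solution

### 3.1. Linearization

Put $h=rQ$ and $g=k\frac{1-r^{2k}}{1+r^{2k}}$. Then
$$\dot h=gh,\qquad\dot g=-h^2,\qquad g^2+h^2=k^2,\qquad\Lambda Q=gQ .$$
For $P_0=(Q,0)$ we have $a=k-g$, $\|P_0\|^2=2k$ and $\mathcal F(P_0)=0$. Define
$$D=\partial_r-\frac{g-1}r=Q\,\partial_r\,Q^{-1},\qquad B=\partial_r-\frac gr=h\,\partial_r\,h^{-1}.$$
With adjoints taken in $L^2(r\,dr)$, we have $D^*q=-(hq)'/h$. Writing $\Delta=\partial_r^2+r^{-1}\partial_r$, one computes
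$$DD^*=-\Delta+\frac{k^2}{r^2},\qquad B^*B=DD^*-2Q^2,\qquad BB^*=-\Delta+\frac{k^2+1+2g}{r^2}.\tag{3.1}$$
The linearization of $\mathcal F$ at $P_0$ is $\mathcal L(p,q)=(Mq,-Lp)$, where
$$Lp=Dp+\frac{2Q}r\int_0^rQ\operatorname{Re}p\ r\,dr,\qquad Mq=D^*q-2iQ\int_0^rQ\operatorname{Im}q\,dr .$$
In $LMq$, the nonlocal part of $L$ contributes $-2Q^2\operatorname{Re}q$, and that of $M$ contributes $-2iQ^2\operatorname{Im}q$. Hence
$$LM=B^*B.\tag{3.2}$$

We will repeatedly solve the following ODE.

**Lemma 3.1.** *Let $j$ be an integer with $2\le j<2k$, and let $F=O(r^j)$ and $H=O(h^2r^j)$ be real. The system*
$$\dot\varphi=-\alpha+F,\qquad\dot\alpha=2h^2\varphi+H$$
*has a unique solution that tends to zero at $r=0$. It satisfies $\varphi=O(r^j)$, $\alpha=O(r^j\langle r\rangle^{-j})$, and*
$$r\partial_r(h^2\varphi-g\alpha)=h^2F-gH.\tag{3.3}$$

*Proof.* On $(0,1]$ use Volterra iteration. On $[1,\infty)$ apply Gronwall's inequality to $|\alpha|+r^{-j-1/2}|\varphi|$. The coefficients and the sources are integrable against $dr/r$, so $\alpha$ is bounded. Integrating the first equation then bounds $\varphi$. The derivative bounds and (3.3) follow from the equations. ∎

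### 3.2. Expansion to third order

Let $\beta=\xi+i\eta$ and $\nu$ be complex parameters, to which we assign degrees 1 and 2. Let $\delta$ be the real vector field on parameter space given by
$$\delta\beta=\nu-i\eta\beta,\qquad\delta\nu=\bar\beta\nu .$$
It raises the degree by one. The *residual* of a family $P=P_{\beta,\nu}$ is
$$\mathcal R[P]=\delta P-\xi\Lambda P-ik\eta P-\mathcal F(P).$$

**Lemma 3.2.** *There are $P_1=(0,\beta h/2)$, $P_2=(Qf,0)$ and $P_3=(0,q_3)$ with the following properties. Each $P_j$ is a homogeneous polynomial of degree $j$ in the real parameters, with coefficients $O(Qr^j)$. The residual of $P_0+\dots+P_3$ has no terms of degree $\le3$. The degree two part of $\|P_0+P_1+P_2\|^2$ is*
$$c_*(|\beta|^2-2\operatorname{Re}\nu),\qquad c_*=\frac{\pi}{2k\sin(\pi/k)}.\tag{3.4}$$

*Proof.* In this proof $\int$ without limits means $\int_0^\infty\cdot\,dr/r$. A beta integral gives $\int r^2h^2=2\pi/\sin(\pi/k)=4kc_*$. Differentiating $r^2h^2$ and $gr^2h^2$ gives
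$$\int(1+g)r^2h^2=0,\qquad\int g(1+g)r^2h^2=\frac12\int r^2h^4.\tag{3.5}$$

*Degree 1.* The degree one part of $\Phi$ is $\eta(g-k)$. The equation is $-\beta gQ-D^*(\beta h/2)=0$, which holds.

*Degree 2.* Let $a_2$ be the degree two part of $a$, and put $\Xi=\beta^2(1+g)-\nu$. The equations are
$$\dot f=-a_2+\tfrac12r^2\Xi,\qquad\dot a_2=h^2\big(2\operatorname{Re}f+\tfrac14|\beta|^2r^2\big).\tag{3.6}$$
Lemma 3.1 gives $\operatorname{Re}f$ and $a_2$, and integration from $0$ gives $\operatorname{Im}f$. Thus $f=O(r^2)$. By (3.3) and (3.5), $a_2(\infty)$ equals (3.4). In particular $\delta a_2(\infty)=0$.

*Degree 3.* The equation is $Mq_3=Q\Sigma$, where
$$\Sigma=\delta f-\xi\dot f-\beta gf-\tfrac12\beta a_2+i\int_0^rh^2\operatorname{Im}(\beta\bar f)\frac{dr}r=O(r^2).$$
We claim the two solvability conditions
$$\int h^2\operatorname{Re}\Sigma=0,\qquad\int gh^2\operatorname{Im}\Sigma=0.\tag{3.7}$$

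Any family $P=(u,v)$ satisfies the charge identity
$$2r^2\operatorname{Re}\big(\bar P\cdot\mathcal R[P]\big)=r\partial_r\big(\delta a-\xi\dot a+2r\operatorname{Re}(\bar uv)\big).$$
For $P=P_0+P_1+P_2$, its degree three part is
$$2h^2\operatorname{Re}\Sigma=r\partial_r\big(\delta a_2-\xi\dot a_2+h^2\operatorname{Re}(\beta\bar f)\big).$$
Since $\delta a_2(\infty)=0$, the first condition follows.

For the second, differentiate $\operatorname{Im}\Sigma$ and use (3.6):
$$\operatorname{Im}\dot\Sigma=\tfrac12r^2\operatorname{Im}\big[\delta\Xi-2\xi\Xi-\xi\dot\Xi-g\beta\Xi\big]+\eta\big(ga_2+\tfrac12\dot a_2\big)-\tfrac14\eta|\beta|^2r^2h^2 .$$
The square bracket equals
$$3\beta\nu(1+g)-\beta^3(1+g)(2+g)+\xi\beta^2h^2 .$$
Also $h^2(ga_2+\frac12\dot a_2)=\frac12r\partial_r(h^2a_2)$. By (3.5),
$$-2\int gh^2\operatorname{Im}\Sigma=\int h^2\operatorname{Im}\dot\Sigma=\frac14\big(-\operatorname{Im}\beta^3+2\xi\operatorname{Im}\beta^2-\eta|\beta|^2\big)\int r^2h^4=0 .$$
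This proves (3.7).

Now set $h\operatorname{Re}q_3=-\int_0^rh^2\operatorname{Re}\Sigma\,dr/r$. By (3.7), this is $O(h^2r^2)$ at both ends. Next let $(\varphi,\alpha)$ be given by Lemma 3.1 with $F=0$ and $H=h^2\operatorname{Im}\Sigma$, and set $h\operatorname{Im}q_3=\dot\varphi=-\alpha$. Then $Mq_3=Q\Sigma$. Near zero, the equation for $\alpha$ gives $\alpha=O(h^2r^2)$. Near infinity the same bound follows from
$$h^2\varphi-g\alpha=\int_r^\infty gh^2\operatorname{Im}\Sigma\,\frac{dr}r .$$
Thus $q_3=O(Qr^3)$. ∎

### 3.3. Higher-order terms

We need further terms only for $\eta=\nu=0$. There $\delta$ vanishes, and we look for real solutions. With $U=ru$, $V=rv$, $G=k-a$ and $\rho=\xi r$, the equation $\mathcal R=0$ reads
$$\dot V+(G-1)V=\rho\dot U,\qquad\dot U-GU=\rho\dot V,\qquad\dot G=-U^2-V^2.\tag{3.8}$$
Introduce the following power series in $\rho$:
$$\zeta=\frac{1-\sqrt{1-\rho^2}}\rho,\qquad\omega=\frac{1+\zeta^2}{1-\zeta^2},\qquad E=\frac1{(1+\zeta^2)^k(1-\zeta^2)} .$$
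They satisfy $\rho=2\zeta/(1+\zeta^2)$, $\dot\zeta=\omega\zeta$ and $\dot E=(\omega-1)(\omega-k)E$.

If $V=\zeta U$, the first two equations in (3.8) both reduce to $\dot U=\omega(G+\omega-1)U$. Substituting $U=hEe^\varphi$ and $G=g-\alpha$ turns (3.8) into
$$\dot\varphi=-\alpha+(\omega-1)(g+k-\alpha),\qquad\dot\alpha=h^2\big((1+\zeta^2)E^2e^{2\varphi}-1\big).$$

We solve this modulo $\xi^{k+3}$ by $\varphi=\sum\xi^j\varphi_j$ and $\alpha=\sum\xi^j\alpha_j$, summing over even $j$ with $2\le j\le k+2$. Since $k+2<2k$, Lemma 3.1 applies inductively. It gives $\varphi_j=O(r^j)$ and $\alpha_j=O(r^j\langle r\rangle^{-j})$.

At infinity the $\alpha_i$ are bounded and $g+k=O(r^{-2k})$. The first equation therefore improves the bound to $\varphi_j=O(r^{j-2}\log r)$ for $r\ge2$.

Let $Y_j$ be the coefficient of $\xi^j$ in $(u,v)$. Only its first component is nonzero for even $j$, and only its second for odd $j$. That component is $O(Qr^j)$. For $r\ge2$ it equals
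$$Q\big(d_jr^j+O(r^{j-2}\log r)\big),\qquad\text{where }\ \sum_jd_j\rho^j=(1+\zeta)E.\tag{3.9}$$

The leading coefficients $d_j$ vanish just beyond $j=k$. Indeed,
$$(1+\zeta)E=\Big(\frac\rho2\Big)^k\frac{\zeta^{-k}}{1-\zeta}=\Pi(\rho)+O(\rho^{2k+1}),\qquad\Pi(\rho)=\Big(\frac\rho2\Big)^k\sum_{i=-k}^k\zeta^i .$$
Because $\zeta+\zeta^{-1}=2/\rho$, the function $\Pi$ is a polynomial of degree at most $k$. Since $\zeta=-1$ at $\rho=-1$, we obtain
$$d_{k+1}=d_{k+2}=0,\qquad\Pi(-1)=2^{-k}.\tag{3.10}$$
Consequently $Y_j=O(r^{-1}\log r)$ at infinity for all $j\le k+2$.

For $j\le3$ and $\eta=\nu=0$ we have $P_j=\xi^jY_j$. This is clear for $j\le1$. For $j=2,3$, both sides solve the same equations with the same behaviour at $r=0$.

### 3.4. The profile

From now on $b=-\xi$ is small and positive. Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$P=\sum_{j=0}^3P_j+\sum_{j=4}^{k+2}\xi^jY_j,\qquad\mathbf Q_{\beta,\nu}=\chi(r/R)P,\qquad R=b^{-2k-6}.$$
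Every coefficient of the polynomial $P$ is $O(\Theta)$, where $\Theta=r^2\langle r\rangle^{-11/4}\in X_1$.

Let $\mathcal N$ be the real span of the six functions
$$(gQ,0),\quad(iQ,0),\quad(0,h/2),\quad(0,ih/2),\quad\partial_{\operatorname{Re}\nu}P_2,\quad\partial_{\operatorname{Im}\nu}P_2.\tag{3.11}$$
Each of them is real or purely imaginary.

**Proposition 3.3.** *Suppose $|\eta|\le b^k$ and $|\nu|\le b^{k+1}$.*

(a) $\|\mathcal R[\mathbf Q]\|_{X_1}\lesssim b^{k+3}$.

(b) *$\mathbf Q=(Q,-bh/2)+\widetilde{\mathbf Q}$, where $\widetilde{\mathbf Q}=O(b^2\Theta)$ and $\||\widetilde{\mathbf Q}|_2\|\lesssim b^2$. Moreover $\|\mathbf Q\|^2=2k+c_*b^2+O(b^{5/2})$.*

(c) *The functions $\Lambda\mathbf Q$, $i\mathbf Q$ and the four real parameter derivatives of $\mathbf Q$ differ from the functions (3.11) by $O(b)$ in $X_1$.*

(d) *At $r=(1+\sigma)/b$ with $|\sigma|\le\frac12$, the components of $\mathbf Q$ satisfy*
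$$\big|r(\mathbf Q^1+\mathbf Q^2)-2k(b/2)^k\big|\lesssim b^k(|\sigma|+b)+b^{-1/4}(|\eta|+|\nu|).$$

*Proof.* (a) The polynomial $\mathcal R[P]$ contains no monomial of degree $\le3$, and no pure power $\xi^j$ with $j\le k+2$. The remaining monomials are bounded by $b^3|\eta|+b^2|\nu|+b^{k+3}\lesssim b^{k+3}$. The linear part of $\mathcal F$ does not contribute to them, so their coefficients are $O(\Theta)$.

The integrals in $\mathcal F$ start at the origin, so $\mathcal R[\mathbf Q]=\mathcal R[P]$ for $r\le R$. For $r\ge R$ we have $\mathcal R[\mathbf Q]=O(\Theta)$. This region contributes at most $CR^{-3/4}$.

(b) The coefficients of $P_0,P_1,P_2$ are $O(r^{-2})$ at infinity. The other coefficients, and their $r\partial_r$ derivatives, have norm $\lesssim|\log b|^{3/2}$ on $r\le2R$. Now use (3.4).

(c) This is clear for $P$. The cutoff changes these functions by at most $Cb^{-1}R^{-3/4}$ in $X_1$.

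(d) By (3.9) and (3.10), the pure powers of $\xi$ contribute $h(r)\big(\Pi(-1-\sigma)+O(b^2|\log b|)\big)$. The other monomials contribute at most $C(|\eta|+|\nu|)r\Theta(r)$. ∎

## 4. A Lyapunov functional

For $\varepsilon=(p,q)$ set
$$w=r^{1/2}Bq,\qquad z=r^{1/2}BLp,\qquad\mathbf e=|z|^2+|w'|^2+\Omega|w|^2,\qquad\Omega=\frac{k^2+\frac34+2g}{r^2}.$$
Since $g$ decreases from $k$ to $-k$, we have $\Omega\simeq r^{-2}$ and $-\Omega'\ge2\Omega/r$. Define the quadratic form
$$\mathcal E(\varepsilon)=\int_0^\infty\big(\mathbf e-\kappa\operatorname{Re}(\bar zw')\big)dr,\qquad\kappa=\frac r{1+r}.$$
Then $\mathcal E\simeq\int\mathbf e\,dr$. We denote its differential by $\mathcal E'(\varepsilon)[\,\cdot\,]$.

We have $BL=BD+K$, where
$$Kp=2Q^2\operatorname{Re}p-\frac{4Q}{r^2}\int_0^rQ\operatorname{Re}p\ r\,dr .$$
By (2.1) and $k\ge3$,
$$|Kp|_1+|K\Lambda p|\lesssim\langle r\rangle^{-5}\|p\|_{X_{-1}}.\tag{4.1}$$
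Hence $\int\langle r\rangle^{2j}\mathbf e\,dr\lesssim\|\varepsilon\|_{X_j}^2$ for $j=0,\pm1$. It follows that
$$|\mathcal E'(\varepsilon)[F]|\lesssim\min\big(\|\varepsilon\|_X\|F\|_X,\ \|\varepsilon\|_{X_{-1}}\|F\|_{X_1}\big).\tag{4.2}$$

*The kernel of $\varepsilon\mapsto(w,z)$ in $X_{-1}$ is exactly $\mathcal N$.* To see this, note that $w=z=0$ means $q\in\mathbb Ch$ and $Lp\in\mathbb Ch$. If $Lp=0$, then by (2.1) the function $p/Q$ has a limit at $0$. This limit determines $p$, by Volterra uniqueness. So the kernel has real dimension at most six.

On the other hand, $L(gQ)=L(iQ)=0$. By (3.6), $L$ maps the first components of the last two functions in (3.11) to $-h/2$ and $-ih/2$. So the six functions are independent and lie in the kernel.

Fix $Z_1,\dots,Z_6\in C_c^\infty((0,\infty);\mathbb C^2)$ dual to (3.11), each real or purely imaginary.

**Lemma 4.1.** *Let $j\in\{0,-1\}$. If $\varepsilon\in X_j$ and $\langle\varepsilon,Z_i\rangle=0$ for all $i$, then $\int\langle r\rangle^{2j}\mathbf e\,dr\simeq\|\varepsilon\|_{X_j}^2$.*

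*Proof.* Suppose a weight $\varpi$ is comparable to a positive power of $r$ on $(0,1)$ and to a negative power on $(1,\infty)$. Integrating from $r=1$ and using Young's inequality in $\log r$ gives
$$\|\varpi y\|_{L^2(dr/r)}\lesssim|y(1)|+\|\varpi\dot y\|_{L^2(dr/r)} .$$
Apply this with $(y,\varpi)$ equal to
$$(q/h,\ \langle r\rangle^jQ),\qquad(Dp/h,\ \langle r\rangle^jh),\qquad(p/Q,\ \langle r\rangle^jQ/r).$$
The last choice uses $k\ge3$. Recovering the derivatives from the definitions of $B$ and $D$, we get
$$\|\varepsilon\|_{X_j}^2\lesssim\int\langle r\rangle^{2j}\mathbf e\,dr+\|Kp\|^2+|\varepsilon|_1(1)^2.\tag{4.3}$$

If the lemma failed, there would be a sequence of norm one in $X_j$, satisfying the orthogonality conditions, along which the integral tends to zero. A subsequence converges weakly and in $C^1_{\rm loc}(0,\infty)$. Its limit lies in $\mathcal N$ and is orthogonal to all $Z_i$, so it is zero. By (2.1), (4.1) and dominated convergence, $\|Kp\|\to0$ along the subsequence. This contradicts (4.3). ∎

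**Lemma 4.2.** *Let $\varepsilon=O(r^2)$ be smooth, vanish for large $r$, and be orthogonal to the $Z_i$. Then, for some constant $c>0$,*
$$\mathcal E'(\varepsilon)[\mathcal L\varepsilon]\le-c\|\varepsilon\|_{X_{-1}}^2,\qquad\big|\mathcal E'(\varepsilon)[\Lambda\varepsilon]-4\mathcal E(\varepsilon)\big|\lesssim\|\varepsilon\|_X\|\varepsilon\|_{X_{-1}} .$$

*Proof.* At the origin $w=O(r^{3/2})$ and $z=O(r^{1/2})$. For large $r$, $w=0$ and $z=r^{1/2}Kp$. So there are no boundary terms below.

By (3.1) and (3.2), the pair $(w,z)$ associated with $\mathcal L\varepsilon$ is $(-z,\,-w''+\Omega w)$. The derivative of $\int\mathbf e\,dr$ in this direction vanishes. The derivative of $\int\kappa\operatorname{Re}(\bar zw')\,dr$ is
$$\frac12\int\Big(\kappa'\big(|z|^2+|w'|^2\big)-(\kappa\Omega)'|w|^2\Big)dr\ \ge\ \frac12\int\kappa'\,\mathbf e\,dr .$$
Here we used $-\Omega'\ge2\Omega/r$ and $\kappa/r\ge\kappa'$. Since $\kappa'=(1+r)^{-2}$, Lemma 4.1 gives the first claim.

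For the second claim, use
$$B\Lambda=(\Lambda+1)B-h^2/r,\qquad D\Lambda=(\Lambda+1)D-h^2/r .$$
Together with (4.1), these show that the pair associated with $\Lambda\varepsilon$ is $(\dot w+\frac32w,\ \dot z+\frac52z)$, plus a pair for which $\int\mathbf e\,dr\lesssim\|\varepsilon\|^2_{X_{-1}}$. After integration by parts, the main part contributes
$$4\mathcal E+\int\big(2Q^2|w|^2+\dot\kappa\operatorname{Re}(\bar zw')\big)dr .$$
Since $|\dot\kappa|\lesssim\langle r\rangle^{-1}$, the claim follows. ∎

**Lemma 4.3.** *Let $\mathbf Q$ be as in Proposition 3.3. Put $n=\|\varepsilon\|_X$ and $\ell=\|\varepsilon\|_{X_{-1}}$, and assume $n\le1$ and $\|\varepsilon\|\lesssim1$. Then $\mathcal G=\mathcal F(\mathbf Q+\varepsilon)-\mathcal F(\mathbf Q)-\mathcal L\varepsilon$ satisfies*
$$\|\mathcal G\|_X\lesssim b\ell+b^2n+n^{5/4}.$$

*Proof.* The cubic part of $\mathcal F(\psi)$ is $\mathcal V(\psi,\psi)\psi$. Here $\mathcal V$ is the symmetric real-bilinear form with
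$$\mathcal V(\psi,\psi)=i\Phi+\frac ar\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Direct differentiation gives
$$|\mathcal V(\psi_1,\psi_2)\psi_3|_2\lesssim|\psi_3|_2\int_0^r|\psi_1||\psi_2|\,dr+r\sum_{\rm cyc}|\psi_1|_1|\psi_2||\psi_3|.\tag{4.4}$$

*Terms linear in $\varepsilon$.* Insert the expansion in Proposition 3.3(b). The terms of order $b^0$ cancel against $\mathcal L\varepsilon$. Since $\mathcal V(P_0,(0,h))=0$, the terms of order $b$ are
$$-b\,\mathcal V(P_0,\varepsilon)(0,h)-b\,\mathcal V((0,h),\varepsilon)P_0 .$$
We have $Q,h=O(r^2\langle r\rangle^{-5})$ and $|\varepsilon|_1\lesssim r\langle r\rangle\ell$. So (4.4) bounds these terms by $Cb\ell$ in $X$.

Each remaining linear term contains $b^2$ and two factors that are $O(\Theta)$. It is bounded by $Cb^2n$, because $|\varepsilon|\lesssim rn$ and
$$\int_0^\infty\Theta^2dr+\sup r\Theta^2+\Big\|r^{-2}\Theta\int_0^r\Theta\,r\,dr\Big\|<\infty .$$

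*Higher-order terms.* These are $2\mathcal V(\mathbf Q,\varepsilon)\varepsilon+\mathcal V(\varepsilon,\varepsilon)(\mathbf Q+\varepsilon)$. By interpolation, $\|\varepsilon/r\|+\|\varepsilon'\|\lesssim n^{1/2}$. Therefore
$$\sup r|\varepsilon|^2+\int_0^\infty|\varepsilon|\big(|\varepsilon|+|\mathbf Q|\big)dr\lesssim n^{1/2},\qquad\int_0^r|\varepsilon|^2dr\lesssim r^2n^{3/2}.$$
Since $\||\mathbf Q|_2\|\lesssim1$, the integral terms in (4.4) contribute at most $Cn^{3/2}$. The local terms contribute at most $Cn\sup r|\varepsilon|(|\varepsilon|+\Theta)\lesssim n^{5/4}$. ∎

## 5. Construction of the blow-up solutions

### 5.1. Setup

Define
$$\Gamma(\tau)=\big(1-\chi(r/b_0^{k+3})\big)\mathbf Q_{\beta_0,0},\qquad\beta_0=-b_0+i\tau b_0^{k+1/4}.$$
This spinor is smooth and supported in $|x|<1/\lambda_0$. It differs from $\mathbf Q_{\beta_0,0}$ by $O(b_0^{k+3})$ in $X\cap L^2$. By Proposition 3.3(b), it is $O(b_0)$-close to $(Q,0)$ in $H^2$.

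We decompose the solution of (2.3) as
$$\psi(t,r)=\frac{e^{i\gamma}}\lambda\,\Psi\Big(t,\frac r\lambda\Big),\qquad\Psi=\mathbf Q_{\beta,\nu}+\varepsilon,\qquad\langle\varepsilon,Z_i\rangle=0\quad(1\le i\le6).$$
On the supports of the $Z_i$, the profile $\mathbf Q=P$ is polynomial in the parameters. When $\beta$, $\nu$ and $\|\varepsilon\|_X$ are small, the Jacobian of the six conditions with respect to $(\log\lambda,\gamma,\beta,\nu)$ is close to a fixed invertible matrix. The implicit function theorem thus gives locally unique parameters, which are $C^1$ in $t$ and continuous in the data. At $t=0$,
$$|\lambda/\lambda_0-1|+|\gamma|+|\beta-\beta_0|+|\nu|+\|\varepsilon\|_X\lesssim b_0^{k+3}.\tag{5.1}$$

Introduce the time $s$ by $ds=dt/\lambda$. Put $S(r)=i\lambda^2e^{-i\gamma}(W\psi)(\lambda r)$, so that $\|S\|_X=\lambda^3\|W\psi\|_X$. Set
$$\mathfrak m=\big(\lambda_s/\lambda+b,\ \ \gamma_s+k\eta,\ \ \beta_s-\delta\beta,\ \ \nu_s-\delta\nu\big).$$
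Then (2.3) becomes
$$\varepsilon_s=\mathcal L\varepsilon+\frac{\lambda_s}\lambda\Lambda\varepsilon-i\gamma_s\varepsilon+\mathcal G-\mathcal R[\mathbf Q]+\mathcal M+S,\tag{5.2}$$
where, identifying $\mathbb C$ with $\mathbb R^2$ in the last two terms,
$$\mathcal M=\mathfrak m_1\Lambda\mathbf Q-i\mathfrak m_2\mathbf Q-\mathfrak m_3\cdot\nabla_\beta\mathbf Q-\mathfrak m_4\cdot\nabla_\nu\mathbf Q .$$

Let $N=5k+20$, and keep the notation $n,\ell$ of Lemma 4.3. Let $T_*\le1$ be the supremum of the times up to which the solution and its decomposition exist and satisfy
$$0<b<2b_0,\quad\lambda<b^N,\quad\|S\|_X<\lambda^{1/5},\quad n<b^{k+2},\quad|\nu|<b^{k+1},\quad|\eta|<b^k.\tag{5.3}$$
By (5.1) and Lemma 2.1, $T_*>0$. Note that (5.3) implies $\|S\|_X\le b^{k+4}$. Conservation of charge gives $\|\varepsilon\|\lesssim1$.

### 5.2. Improving the bootstrap bounds

**Proposition 5.1.** *We have $T_*<1$. On $[0,T_*)$ the function $\lambda b^{-N}$ decreases, and*
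$$b^2\le3b_0^2,\qquad\|S\|_X\lesssim\lambda^{1/4},\qquad n+|\mathfrak m|\lesssim b^{k+5/2},\qquad|\nu|\lesssim b^{k+3/2}.$$

*Proof.* *Modulation equations.* Pair (5.2) with each $Z_i$. By Proposition 3.3 and Lemma 4.3,
$$|\mathfrak m|\lesssim n+b^{k+3}\lesssim b^{k+2}.\tag{5.4}$$
In particular,
$$\lambda_t=\frac{\lambda_s}\lambda=-b+O(b^{k+2}),\qquad b_s=-\operatorname{Re}\nu-\eta^2+O(b^{k+2})=O(b^{k+1}),\qquad\gamma_s=O(b^k).\tag{5.5}$$
Hence $\lambda b^{-N}$ decreases and $\lambda_t\le-\frac12\lambda^{1/4}$. This gives $T_*\lesssim\lambda_0^{3/4}$, so $T_*<1$. Lemma 2.1 now gives the bound on $S$.

*The bound on $b$.* Since $rQ$ and $rh$ belong to $L^2(r\,dr)$, Proposition 3.3(b) gives
$$|\langle\mathbf Q,\varepsilon\rangle|\lesssim\|\varepsilon/r\|+b^2\|\varepsilon\|\lesssim b^{5/2}+b^2\|\varepsilon\| .$$
Therefore $\|\Psi\|^2\ge2k+\frac12c_*b^2$. The left side is conserved, and initially it is at most $2k+\frac32c_*b_0^2$. So $b^2\le3b_0^2$.

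*The bound on $\varepsilon$.* By Proposition 3.3(c) and (5.4), $\mathcal M$ is an element of $\mathcal N$ plus a term of size $O(b^{k+3})$ in $X_1$. The form $\mathcal E'(\varepsilon)$ vanishes on $\mathcal N$. We apply the second bound in (4.2) to $\mathcal R[\mathbf Q]$ and $\mathcal M$, and the first to $\gamma_s\varepsilon$, $\mathcal G$ and $S$. With Lemmas 4.2 and 4.3, this yields
$$\mathcal E_s\le-c\ell^2-4b\mathcal E+C\ell\big(bn+b^{k+3}\big)+Cn\big(b^2n+n^{5/4}+b^{k+4}\big).$$
Here $\mathcal E\simeq n^2$ and $n^{1/4}\le b^{5/4}$. Young's inequality gives
$$\mathcal E_s\le-3b\mathcal E+Cb^{2k+6}.$$
By (5.5), the quantity $y=\mathcal Eb^{-2k-5}$ satisfies $y_s\le b(C-2y)$. It is initially small by (5.1), so it stays bounded. Thus $n\lesssim b^{k+5/2}$, and (5.4) gives the same bound for $\mathfrak m$.

*The bound on $\nu$.* We now have $\nu_s=\bar\beta\nu+O(b^{k+5/2})$, with $\operatorname{Re}\bar\beta=-b$. So $y=|\nu|b^{-k-3/2}$ satisfies $y_s\le b(C-y/2)$ almost everywhere, and it also stays bounded. ∎

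### 5.3. Choice of $\tau$

It remains to control $\eta$. By Proposition 5.1,
$$\eta_s=b\eta+\operatorname{Im}\nu+\operatorname{Im}\mathfrak m_3=b\eta+O(b^{k+3/2}).$$
Thus $y=\eta b^{-k-1/2}$ satisfies $y_s=b(1+O(b^2))y+O(b)$. There is therefore a constant $K_0$, independent of $b_0$, such that $yy_s>0$ whenever $|y|\ge K_0$. Let
$$I_\pm=\{\tau\in[-1,1]:\ \pm y(t)>K_0\text{ for some }t<T_*\}.$$
These sets are disjoint by the monotonicity just noted. They are relatively open by continuous dependence on the data. For $\tau=\pm1$ we have $\pm y(0)\simeq b_0^{-1/4}$, so $\pm1\in I_\pm$. By connectedness, some $\tau\in(-1,1)$ lies in neither set. For this $\tau$,
$$|\eta|\le K_0b^{k+1/2}\quad\text{on }[0,T_*).\tag{5.6}$$

Now suppose that $m=\mu=0$ and that $\varepsilon_*$ is real, and take $\tau=0$. The system (1.1), (2.2) has the symmetry
$$(\psi,A_0,A_1,A_2)(t,x)\mapsto(\bar\psi,-A_0,-A_1,A_2)(t,x_1,-x_2),$$
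where the bar denotes complex conjugation. This symmetry fixes the data. So $u,v$ stay real and $\vartheta=0$. By local uniqueness of the decomposition, $\gamma=\eta=\operatorname{Im}\nu=0$. Hence (5.6) holds with $\tau=0$. Only (5.6) is used from here on, so statement 3 will follow along with the rest.

We claim that $\lambda(t)\to0$ as $t\to T_*$. Otherwise the decreasing function $\lambda$ has a positive limit, and $b>\lambda^{1/N}$ is bounded below. Then $\psi$ is bounded in $H^2$ and extends past $T_*$. The parameters have bounded $t$-derivatives, so they converge. By Proposition 5.1 and (5.6), all inequalities in (5.3) are still strict at $T_*$. This contradicts the definition of $T_*$.

By Proposition 3.3(b) and the inequality $\|\varepsilon\|_{L^\infty}^2\lesssim\|\varepsilon\|\,n$,
$$\|\Psi-P_0\|_{L^\infty}\lesssim b.\tag{5.7}$$
Therefore $\|\psi(t)\|_{L^\infty}\simeq\lambda(t)^{-1}\to\infty$. The solution blows up at $T=T_*<1$.

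## 6. The rate and the concentrated charge

Let $\bar b(t)=\sup_{[t,T)}b\le2b_0$. By (5.5), $(\lambda/b)_t=-1+O(b^2)$. Also $\lambda/b\le\lambda^{1-1/N}\to0$. Integrating from $t$ to $T$, we find that the backward light cone lies at the rescaled radius
$$r_*=\frac{T-t}{\lambda}=\frac{1+O(\bar b^2)}b.\tag{6.1}$$

Consider the excess charge inside the cone,
$$\mathcal Q(t)=\int_0^{T-t}|\psi|^2r\,dr-2k=\int_0^{r_*}|\Psi|^2r\,dr-2k .$$
The norm of $\varepsilon$ on $r\le r_*$ is at most $r_*^2n\lesssim b^{k+1/2}$. By Proposition 3.3(b), the norm of $\mathbf Q$ on $r\ge r_*$ is $O(b^2)$. Hence
$$\mathcal Q=c_*b^2\big(1+O(b^{1/2})\big).\tag{6.2}$$

The radial current is $2\operatorname{Re}(\bar uv)$. Local conservation of charge therefore gives the exact identity
$$(T-t)\,\mathcal Q'(t)=-\big|r_*(\Psi^1+\Psi^2)(r_*)\big|^2 .$$
By (2.1), $|r_*\varepsilon(r_*)|\lesssim r_*^2n\lesssim b^{k+1/2}$. Proposition 3.3(d), together with (5.6) and (6.1), then gives
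$$(T-t)\,\mathcal Q'=-4k^2(b/2)^{2k}\big(1+O(\bar b^{1/4})\big).\tag{6.3}$$

Combining (6.2) and (6.3), we obtain
$$(T-t)\frac{d}{dt}\Big(\frac{\mathcal Q}{4c_*}\Big)^{1-k}=\frac{k^2(k-1)}{c_*}\big(1+O(\bar b^{1/4})\big).$$
The right side is bounded below by a positive constant. So $\mathcal Q\to0$, and by (6.2), $\bar b\to0$. Integrating the same equation again now yields
$$(b/2)^{2-2k}=\Big(\frac{k^2(k-1)}{c_*}+o(1)\Big)|\log(T-t)| .$$
With (3.4) and (6.1), this is the rate in statement 1. The convergence of the profile follows from (5.7).

Since $\mathcal Q\to0$, the charge in $|x|<T-t$ tends to $4\pi k$. To finish statement 2, fix $\epsilon>0$. Choose first $t_0<T$ and then $\rho>0$ so that at time $t_0$ the charge in $|x|<T-t_0+\rho$ is at most $4\pi k+\epsilon$. The charge in $|x|<T-t+\rho$ is nonincreasing in $t$. So the charge in $|x|<\rho$ stays below $4\pi k+\epsilon$ on $[t_0,T)$. This proves statement 2 and completes the proof of the Theorem. ∎
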